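# The Vlasov–Poisson and Hartree–Fock limits of many fermions with Coulomb interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional Vlasov–Poisson equation from the Schrödinger equation for $N$ fermions in the scaling $\hbar\sim N^{-1/3}$. The interaction is the exact Coulomb or gravitational potential, without cutoff, and the time interval is arbitrary. The main estimate holds for every fermionic state, pure or mixed, and gives the rate $N^{-1/6+o(1)}$, whose exponent is optimal. We also derive the time-dependent Hartree–Fock equation with Coulomb interaction in trace norm, under assumptions on the initial data alone.

## 1. Introduction and results

Let $N\ge3$, $h=2\pi\hbar=N^{-1/3}$ and $P=-i\hbar\nabla$. Any other scaling $\hbar=cN^{-1/3}$ reduces to this one by rescaling time and the coupling constant. Consider

$$H_N=\sum_{j=1}^N\frac{|P_j|^2}2+\frac1N\sum_{j<k}K(x_j-x_k),\qquad K(x)=\frac{\kappa}{|x|^a},\quad \kappa\in\mathbb R,\quad 0<a\le1,$$

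on the antisymmetric subspace of $L^2(\mathbb R^{3N})$. The case of interest is $a=1$.

A *fermionic state* is a density operator on this space. It evolves by $\Gamma_N(t)=e^{-itH_N/\hbar}\Gamma_N(0)e^{itH_N/\hbar}$. Its one-particle density matrix $\gamma_N(t)$ satisfies $0\le\gamma_N\le1$ and $\operatorname{tr}\gamma_N=N$.

The expected effective equations are the Vlasov equation

$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=G*\rho,\quad G=-\nabla K,\quad \rho=\int f\,dv,\tag{1}$$

and the Hartree–Fock equation

$$i\hbar\,\partial_t\omega=\big[\tfrac12|P|^2+K*\rho_\omega-X_\omega,\ \omega\big],\tag{2}$$

where $\rho_\omega(x)=N^{-1}\omega(x,x)$ and $X_\omega(x,y)=N^{-1}K(x-y)\,\omega(x,y)$.

### 1.1 Previous results

For regular potentials, (1) was derived by Narnhofer–Sewell [NS] and Spohn [Sp]; see also [GP1, CLL1] and the recent [CS]. The Hartree and Hartree–Fock equations were derived in [EESY, BPS, BJPSS, PP].

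For singular potentials in three dimensions, the best results we know in the joint limit $N\to\infty$, $\hbar\to0$ are the following.

* Chong, Lafleche and Saffirio [CLS1] derived (1) and (2) for $a<\frac12$ and smooth mixed states. Their global regularity theorem [CLS2] extends this to all times. For $\frac12\le a\le1$ their results require a cutoff or a time interval that shrinks with $N$. They state the Coulomb case as an open problem.
* Porta, Rademacher, Saffirio and Schlein [PRSS] derived (2) for $a=1$ conditionally. They assume a commutator bound on the Hartree–Fock solution at positive times, which they verify only for stationary translation-invariant states.
* Chen, Lee and Liew [CLL2] derived Vlasov–Poisson from a Coulomb potential with an $N$-dependent cutoff.
* Golse and Paul [GP2] treated the repulsive Coulomb potential for monokinetic limits. The Pauli principle excludes such limits in our scaling.

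For the limit from the Hartree or Hartree–Fock equation to Vlasov–Poisson, see [LiPa, LS]. For classical particles, the two-dimensional Coulomb case and the three-dimensional sub-Coulomb case were obtained recently [DJ, NN].

### 1.2 Notation

Put $\varepsilon=\sqrt\hbar=(2\pi)^{-1/2}N^{-1/6}$ and $\ell=\log N$. For $z=(q,p)\in\mathbb R^6$, define

$$\varphi_z(x)=g(x-q)e^{ip\cdot x/\hbar},\qquad g(x)=(\pi\hbar)^{-3/4}e^{-|x|^2/2\hbar},\qquad \mathcal Tu(z)=h^{-3/2}\langle\varphi_z,u\rangle .$$

The map $\mathcal T:L^2(\mathbb R^3)\to L^2(\mathbb R^6)$ is an isometry. We use the same letter for its tensor powers and set $\operatorname{Op}(\Phi)=\mathcal T^*\Phi\mathcal T$. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ denote the trace and Hilbert–Schmidt norms.

The Husimi function of $\Gamma_N(t)$ is the symmetric probability density

$$F_t(Z)=h^{-3N}\big\langle\varphi_{z_1}\otimes\dots\otimes\varphi_{z_N},\ \Gamma_N(t)\,\varphi_{z_1}\otimes\dots\otimes\varphi_{z_N}\big\rangle,\qquad Z=(z_1,\dots,z_N).$$

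Its marginals are denoted by $F^{(k)}_t$. For a one-particle operator, put $m_\gamma(z)=\langle\varphi_z,\gamma\varphi_z\rangle$. Since $Nh^3=1$, we have $F_t^{(1)}=m_{\gamma_N(t)}$ and $\operatorname{tr}(\gamma\operatorname{Op}\phi)=N\int\phi\, m_\gamma$.

For $\lambda\ge1$, let $W_\lambda$ be the 1-Wasserstein distance for the bounded metric

$$d_\lambda\big((q,p),(x,v)\big)=\min\{1,\ \lambda|q-x|+|p-v|\}.$$

Write $W$ for the case $\lambda=1$. It metrizes weak convergence, and $W\le W_\lambda\le\lambda W$. Our measure of the error is

$$D_N(t)=\int W(\mu_Z,f_t)\,F_t(Z)\,dZ,\qquad \mu_Z=\frac1N\sum_j\delta_{z_j}.$$

By convexity, $W(F_t^{(1)},f_t)\le D_N(t)$. Moreover, $D_N(t)\to0$ if and only if $F_t^{(k)}\rightharpoonup f_t^{\otimes k}$ for all $k$, and it suffices to check $k=2$ [Sz, Prop. 2.2].

Throughout, we fix $T>0$ and a weakly continuous solution $f$ of (1), with values in probability densities, such that for some $c>0$

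$$0\le f_0\le1,\qquad \int\big(|x|^2+e^{c|v|^2}\big)f_0<\infty,\qquad \sup_{t\le T}\|\rho_t\|_\infty<\infty.\tag{V}$$

Then $E$ is bounded, continuous, and log-Lipschitz in $x$. Its characteristic flow $\chi_t$ consists of measure-preserving homeomorphisms, and $f_t=f_0\circ\chi_t^{-1}$. In particular $f\in C([0,T];L^1)$. The bound $f_0\le1$ is forced by the Pauli principle.

**For $a=1$ such solutions exist for every $T$.** Lions and Perthame [LiPe] proved, for both signs of $\kappa$, that a datum in $L^1\cap L^\infty$ with all velocity moments has a global solution whose velocity moments and field are bounded on bounded time intervals. A bound $f_0\le C(1+|v|)^{-4}$ is then propagated, and gives the last condition in (V). This covers Fermi–Dirac distributions in a harmonic trap and every compactly supported probability density $f_0\le1$. For $a<1$ we take the solution as given.

A sequence of one-particle operators satisfies **(M)** if, with $C_0$ independent of $N$,

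$$0\le\gamma\le1,\qquad\operatorname{tr}\gamma=N,\qquad\operatorname{tr}\big((|x|^2+|P|^2)\gamma\big)\le C_0N.\tag{M}$$

For such data, (2) has a unique solution of finite kinetic energy, which conserves the energy and the eigenvalues [BDF, Ch]. It is global by the energy bound in Lemma 5.

Constants $C$ may depend on $a,\kappa,T,f$, and on $C_0$ where (M) is assumed. They never depend on $N$. We write

$$C_N=\exp\big(C(\log N)^{3/4}\big)=N^{o(1)}.$$

If $f_0$ has compact support in $v$, the exponent $3/4$ can be replaced by $1/2$ everywhere.

### 1.3 Results

**Theorem 1 (Schrödinger to Vlasov–Poisson).** *For every $N\ge3$ and every fermionic state $\Gamma_N(0)$,*

$$\sup_{t\le T}D_N(t)\le C_N\big(D_N(0)+N^{-1/6}\big).$$

No regularity, quasi-free structure or finite energy is required of $\Gamma_N(0)$. The next statement shows that the theorem applies to every $f_0$ in (V), and that the exponent $1/6$ is optimal.

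**Proposition 2.**

1. *One always has $D_N(t)\ge cN^{-1/6}$, with a universal $c>0$.*
2. *If $\Gamma_N(0)$ is a Slater determinant and $\gamma_N(0)$ satisfies (M), then $D_N(0)\le W(m_{\gamma_N(0)},f_0)+CN^{-1/6}$.*
3. *For every $f_0$ as in (V), there are such Slater determinants with $D_N(0)\le CN^{-1/6}$.*

**Theorem 3 (Hartree–Fock to Vlasov–Poisson).** *If $\omega_N$ solves (2) and $\omega_N(0)$ satisfies (M), then*

$$\sup_{t\le T}W(m_{\omega_N(t)},f_t)\le C_N\big(W(m_{\omega_N(0)},f_0)+N^{-1/6}\big).$$

*Furthermore, in both Theorem 1 and this theorem, the left side tends to zero whenever the initial error does, however slowly.*

Let $\mathcal S(\Gamma)=-\operatorname{tr}\Gamma\log\Gamma$ and $\mathfrak s(u)=-u\log u-(1-u)\log(1-u)$.

**Theorem 4 (Schrödinger to Hartree–Fock).** *Let $\omega_N$ solve (2), where $\omega_N(0)$ satisfies (M) and $\|\gamma_N(0)-\omega_N(0)\|_1=o(N)$. Assume one of the following.*

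*(a) Zero temperature: $f_0=\mathbf 1_\Omega$ and $W(m_{\omega_N(0)},f_0)\to0$.*

*(b) Positive temperature: $\gamma_N(0)$ satisfies (M), $D_N(0)\to0$, and $\liminf N^{-1}\mathcal S(\Gamma_N(0))\ge\int\mathfrak s(f_0)$.*

*Then $\gamma_N(t)$ and $\omega_N(t)$ are both within $o(N)$ of $\operatorname{Op}(f_t)$ in trace norm, uniformly for $t\le T$. In particular,*

$$\sup_{t\le T}\frac1N\|\gamma_N(t)-\omega_N(t)\|_1\to0.$$

*In case (a), suppose also that $\Gamma_N(0)$ is a Slater determinant with $\gamma_N(0)=\omega_N(0)$, and that $\Omega$ is compact with $|\{0<\operatorname{dist}(\cdot,\Omega)<s\}|\le Cs$ for $s\le1$. Then*

$$\sup_{t\le T}\frac1N\|\gamma_N(t)-\omega_N(t)\|_1\le C_N\big(W(m_{\omega_N(0)},f_0)+N^{-1/6}\big)^{1/4}.\tag{3}$$

By Weyl's law, case (a) includes a Fermi sea released from a smooth trap of at least quadratic growth. The entropy condition in (b) says that the state has asymptotically the largest entropy compatible with $f_0$. It is modelled on trapped Gibbs states, for which see [LMT].

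Our proofs bypass the uniform Sobolev regularity studied in [CLS2], and we do not establish it for $a=1$. We do not treat the dilute regime $Nh^3\to0$, part of which [CLS1] covers for $a<\frac12$. The exponent in (3) is not claimed to be optimal.

### 1.4 Idea of the proof

Couple $\mu_Z$ to $f_t$ using the *truncated* cost $d_\lambda$. A particle with very large momentum already has maximal cost, so the force acting on it is irrelevant. We only need the force acting on particles of bounded momentum. By the Pauli principle, these particles have bounded spatial density in every state, so the Coulomb singularity is integrable against them, wherever its source lies.

Sections 3 and 4 turn this into an approximate Liouville equation for $F_t$, by means of an exact commutator identity. Section 5 proves a classical stability estimate for that equation.

The coupling method is due to Dobrushin [Do]. The weight $\lambda$ comes from Lazarovici–Pickl [LaP], and small-scale density bounds were used by Hauray–Jabin [HJ]. Pauli bounds on Husimi functions appear in [FLS, CLL1].

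## 2. Preliminaries

Put $w_r(y)=(r^2+|y|^2)^{-1}$ and $Y_r(y)=y\,w_r(y)$. With $d\nu(r)=\frac{2\kappa}\pi\sin(\frac{\pi a}2)\,r^{1-a}dr$, we have

$$K=\int_0^\infty w_r\,d\nu(r),\qquad G=\int_0^\infty2Y_rw_r\,d\nu(r).$$

Define the auxiliary kernel $G_\varepsilon=\int_\varepsilon^\infty2Y_rw_r\,d\nu(r)$. It is odd, and direct integration gives

$$|G_\varepsilon(y)|\le\frac C{(\varepsilon+|y|)^{1+a}},\qquad|\nabla G_\varepsilon(y)|\le\frac C{(\varepsilon+|y|)^{2+a}},\qquad|G-G_\varepsilon|(y)\le C\min\Big\{\frac1{|y|^2},\frac\varepsilon{|y|^3}\Big\}.\tag{4}$$

In particular, by (V),

$$\|E_t-G_\varepsilon*\rho_t\|_\infty\le C\ell\varepsilon,\qquad\|\nabla G_\varepsilon*\rho_t\|_\infty\le C\ell.\tag{5}$$

The map $\operatorname{Op}$ is covariant under phase-space translations. Differentiating this fact gives, for bounded Lipschitz $\Phi$,

$$[x_j,\operatorname{Op}\Phi]=i\hbar\operatorname{Op}(\nabla_{p_j}\Phi),\qquad[P_j,\operatorname{Op}\Phi]=-i\hbar\operatorname{Op}(\nabla_{q_j}\Phi).\tag{6}$$

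Thus $\operatorname{Op}\Phi$ is bounded on $H^1$. Its expectation can therefore be differentiated along solutions of finite kinetic energy, with commutators understood as quadratic forms.

We use the Pauli principle in the following form. If $\psi$ is antisymmetric in $n$ variables and $\phi\in L^2(\mathbb R^3)$, then

$$\Big\|\int\overline{\phi(x)}\,\psi(x,\cdot)\,dx\Big\|^2\le\frac1n\|\phi\|^2\|\psi\|^2.\tag{7}$$

**Lemma 5.** *If $\omega_N(0)$ satisfies (M), then $\operatorname{tr}|P|^2\omega_N(t)\le CN$. If $\gamma_N(0)$ satisfies (M), then so does $\gamma_N(t)$, uniformly for $t\le T$.*

*Proof.* The Lieb–Thirring inequality [LT] states that $\operatorname{tr}(\frac14|P|^2-V)_-\le C\hbar^{-3}\int V_+^{5/2}$. Apply it to $V=|K(\cdot-y)|\mathbf 1_{|\cdot-y|\le1}$. For $0\le\gamma\le1$ with $\operatorname{tr}\gamma\le N$, it gives

$$\sup_y\operatorname{tr}\big(|K(\cdot-y)|\gamma\big)\le\tfrac14\operatorname{tr}|P|^2\gamma+CN.$$

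Hence the interaction energy is at most $\frac18\operatorname{tr}|P|^2\gamma+CN$ in absolute value, where $\gamma=\omega_N$ or $\gamma_N$. For Hartree–Fock, use $|\omega(x,y)|^2\le\omega(x,x)\omega(y,y)$. For $H_N$, freeze $x_k$, apply the inequality to the other particles, and average over $k$, as in [LL].

Energy conservation now bounds the kinetic energy. Finally, $|\frac d{dt}\operatorname{tr}|x|^2\gamma_N|\le\operatorname{tr}(|x|^2+|P|^2)\gamma_N$, and Grönwall's lemma applies. ∎

## 3. The Coulomb commutator

In this section, $\Psi\in L^2(\mathbb R^{3N};\mathcal K)$ is a unit vector of finite kinetic energy, of one of two types.

* **Type I.** $\mathcal K=\mathbb C$ and $\Psi$ is antisymmetric.
* **Type II.** $\Psi=\psi^{\otimes N}$, where $\psi(x)=N^{-1/2}\sqrt\omega(x,\cdot)\in L^2(\mathbb R^3)$, $0\le\omega\le1$ and $\operatorname{tr}\omega=N$. Here $\mathcal K=L^2(\mathbb R^3)^{\otimes N}$.

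Put $F=\|\mathcal T\Psi\|_{\mathcal K}^2$. For type II, $F=m_\omega^{\otimes N}$.

Let $n(x_2)$ be the probability density of the second position. In both cases, for almost every $x_2$ and all $\phi\in L^2(\mathbb R^3)$,

$$\Big\|\int\overline{\phi(x_1)}\,\Psi(x_1,x_2,\cdot)\,dx_1\Big\|^2\le\frac2N\|\phi\|^2\,n(x_2).\tag{8}$$

For type I, this is (7) in the $N-1$ variables other than $x_2$. For type II, it follows from $\omega\le1$. Note that $\phi$ may depend on $x_2$.

For a function $u(y,q)$ on $\mathbb R^3\times\mathbb R^3$, define

$$\mathcal T[u](Z)=h^{-3N/2}\int\prod_j\overline{\varphi_{z_j}(x_j)}\ u(x_1-x_2,q_1-q_2)\,\Psi(x_1,\dots,x_N)\,dx_1\cdots dx_N.$$

A factor of $u$ that depends only on $q$ can be taken outside $\mathcal T[\cdot]$. Put

$$\Theta(y,q)=1+\frac{|y-q|}\varepsilon,\qquad\|U\|_*=\|U\|_{L^2(|y|\le1)}+\|U\|_{L^\infty(|y|>1)}.$$

**Lemma 6.** *If $L\ge1$ and $|u(y,q)|\le\Theta(y,q)^5\,U(y)$, then*

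$$\big\|\mathbf 1_{|p_1|\le L}\,\mathcal T[u]\big\|_{L^2}\le CL^{3/2}\|U\|_*.$$

*Proof.* Since $g^2$ is a Gaussian probability density of width comparable to $\varepsilon$,

$$\iint g(x_1-q_1)^2g(x_2-q_2)^2\,\Theta(x_1-x_2,q_1-q_2)^{10}\,dq_1dq_2\le C.\tag{9}$$

We treat the parts of $u$ supported in $|y|>1$ and in $|y|\le1$ separately. For the first part, Plancherel's theorem in all the momenta and (9) give $\|\mathcal T[u]\|_{L^2}\le C\|U\|_{L^\infty(|y|>1)}$.

For the second part, fix $z_1$ and $q_2$. Integrate out $z_3,\dots,z_N$ by the isometry and $p_2$ by Plancherel's theorem. Then apply (8), recalling that $h^{-3}=N$:

$$\begin{aligned}\int\|\mathcal T[u]\|_{\mathcal K}^2\,dp_2\,dz_3\cdots dz_N&=h^{-3}\int g(x_2-q_2)^2\,\Big\|\int\overline{\varphi_{z_1}(x_1)}\,u\,\Psi(x_1,x_2,\cdot)\,dx_1\Big\|^2dx_2\\&\le2\iint g(x_1-q_1)^2g(x_2-q_2)^2\,|u|^2\,n(x_2)\,dx_1dx_2.\end{aligned}$$

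By (9), the integral of the last expression over $q_1,q_2$ is at most $C\|U\|^2_{L^2(|y|\le1)}$. Integration over $|p_1|\le L$ gives the factor $CL^3$. ∎

**Proposition 7.** *Let $L\ge1$. Let $\Phi$ be real, bounded and Lipschitz on $\mathbb R^{6N}$, with $|\nabla_{p_j}\Phi|\le\mathbf 1_{|p_j|\le L}$ for $j=1,2$. Then*

$$\Big|\frac i\hbar\big\langle\Psi,[K(x_1-x_2),\operatorname{Op}\Phi]\Psi\big\rangle-\int G_\varepsilon(q_1-q_2)\cdot(\nabla_{p_1}-\nabla_{p_2})\Phi\;F\,dZ\Big|\le CL^3\ell^{3/2}\varepsilon.$$

*The constant depends only on $a$ and $\kappa$.*

*Proof.* Write $y=x_1-x_2$, $q=q_1-q_2$, $A=\operatorname{Op}\Phi$ and $b=(\nabla_{p_1}-\nabla_{p_2})\Phi$. By (6), $[y,A]=i\hbar\operatorname{Op}b$. Since $[w_r(y),A]=-w_r\,[\,|y|^2,A]\,w_r$, we obtain the exact identity

$$\frac i\hbar[w_r,A]=Y_r\cdot\operatorname{Op}(b)\,w_r+w_r\operatorname{Op}(b)\cdot Y_r.$$

Hardy's inequality gives $K(y)\Psi\in L^2$, which justifies integrating the expectation of the left side against $d\nu(r)$. The quantity to be estimated is therefore $\big|2\int d\nu(r)\operatorname{Re}\int b\cdot J_r\,dZ\big|$, where

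$$J_r=\big\langle\mathcal T[Y_r(y)],\mathcal T[w_r(y)]\big\rangle_{\mathcal K}-\mathbf 1_{r\ge\varepsilon}\,Y_r(q)\,w_r(q)\,F.$$

We have $|b|\le\mathbf 1_{|p_1|\le L}+\mathbf 1_{|p_2|\le L}$. By symmetry it suffices to bound $I_r=\int_{|p_1|\le L}|J_r|\,dZ$.

Put $s=\max(r,\varepsilon)$ and $\sigma=(s+|q|)^{1/2}$. Since $s\ge\varepsilon$, every $y'$ on the segment from $y$ to $q$ satisfies

$$\Theta^{-1}(s+|y|)\le s+|y'|\le\Theta\,(s+|y|).\tag{10}$$

*The case $r<\varepsilon$.* Here $J_r=\langle\mathcal T[\sigma^{-1}Y_r(y)],\mathcal T[\sigma w_r(y)]\rangle_{\mathcal K}$. By (10), Lemma 6 applies to the two factors with

$$U_1=|y|^{-1}(\varepsilon+|y|)^{-1/2},\qquad U_2=2(\varepsilon+|y|)^{1/2}(r+|y|)^{-2}.$$

These satisfy $\|U_1\|_*^2\le C\ell$ and $\|U_2\|_*^2\le C(\varepsilon/r+\log(1+1/r))\le C\ell\varepsilon/r$. By Cauchy–Schwarz,

$$I_r\le CL^3\ell\,(\varepsilon/r)^{1/2}.$$

*The case $r\ge\varepsilon$.* Now

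$$J_r=\big\langle\mathcal T[\sigma^{-1}(Y_r(y)-Y_r(q))],\ \mathcal T[\sigma w_r(y)]\big\rangle_{\mathcal K}+\big\langle\mathcal T[\sigma^{-1}Y_r(q)],\ \mathcal T[\sigma(w_r(y)-w_r(q))]\big\rangle_{\mathcal K}.$$

Put $R=r+|y|$. At the point $y$ we have $|Y_r|\le CR^{-1}$, $w_r+|\nabla Y_r|\le CR^{-2}$ and $|\nabla w_r|\le CR^{-3}$. Using (10) and $|y-q|\le\varepsilon\Theta$, we get

$$\sigma w_r(y)+\sigma^{-1}|Y_r(q)|\le C\Theta^5R^{-3/2},$$

$$\sigma|w_r(y)-w_r(q)|+\sigma^{-1}|Y_r(y)-Y_r(q)|\le C\varepsilon\,\Theta^5R^{-5/2}.$$

Lemma 6 gives $I_r\le CL^3\varepsilon\|R^{-3/2}\|_*\|R^{-5/2}\|_*$. The product of the two norms is at most $C\ell^{1/2}/r$ for $\varepsilon\le r\le1$, and at most $Cr^{-4}$ for $r\ge1$.

Since $r^{1-a}\le1$ for $r\le1$, we conclude that

$$\int I_r\,d|\nu|(r)\le CL^3\Big(\ell\int_0^\varepsilon\sqrt{\frac\varepsilon r}\,dr+\varepsilon\ell^{1/2}\int_\varepsilon^1\frac{dr}r+\varepsilon\int_1^\infty\frac{dr}{r^{3+a}}\Big)\le CL^3\ell^{3/2}\varepsilon.\qquad∎$$

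## 4. An approximate Liouville equation

Let $L,\lambda\ge1$. Call a symmetric function $\Phi:\mathbb R^{6N}\to[0,1]$ *$(L,\lambda)$-admissible* if

$$|\Phi(Z)-\Phi(Z')|\le\frac1N\sum_jd_\lambda(z_j,z_j')\qquad\text{and}\qquad\nabla_{z_j}\Phi=0\ \text{ on }\{|p_j|>L\}.$$

Then $|\nabla_{q_j}\Phi|\le\lambda/N$ and $|\nabla_{p_j}\Phi|\le N^{-1}\mathbf 1_{|p_j|\le L}$. Define

$$\mathcal L=\sum_jp_j\cdot\nabla_{q_j}+\frac1N\sum_{j,k}G_\varepsilon(q_j-q_k)\cdot\nabla_{p_j}.$$

For admissible $\Phi$, the function $\mathcal L\Phi$ is bounded.

**Proposition 8.** *Let $F_t$ be either*

* *the Husimi function of the Schrödinger evolution of a pure fermionic state of finite kinetic energy, or*
* *$m_{\omega(t)}^{\otimes N}$, where $\omega$ solves (2) and $\omega(0)$ satisfies (M).*

*Then $F\in C([0,T];L^1)$, and for $2\le k\le N$,*

$$F_t^{(k)}(z_1,\dots,z_k)\le\frac N{N-k+1}\,F_t^{(k-1)}(z_1,\dots,z_{k-1}).\tag{P}$$

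*For every $(L,\lambda)$-admissible $\Phi$,*

$$\Big|\frac d{dt}\int\Phi F_t-\int(\mathcal L\Phi)F_t\Big|\le C(\lambda+L^3\ell^{3/2})\,\varepsilon.\tag{L}$$

*In the first case, $C$ does not depend on the state.*

*Proof.* Continuity in $L^1$ follows from continuity of the state in trace norm.

*Schrödinger evolution.* Contracting $\Psi$ with $\varphi_{z_1}\otimes\dots\otimes\varphi_{z_{k-1}}$ gives an antisymmetric function of $N-k+1$ variables. So (7) gives (P).

Next, $\frac d{dt}\int\Phi F_t=\frac i\hbar\langle\Psi,[H_N,\operatorname{Op}\Phi]\Psi\rangle$. By (6), the kinetic part equals

$$\sum_j\operatorname{Re}\int\nabla_{q_j}\Phi\cdot\langle\mathcal T\Psi,\mathcal TP_j\Psi\rangle_{\mathcal K}\,dZ.$$

Since $(P-p)\varphi_z=-i\hbar(\nabla g)(x-q)e^{ip\cdot x/\hbar}$, Plancherel's theorem gives

$$\|\mathcal TP_j\Psi-p_j\mathcal T\Psi\|_{L^2}=\hbar\|\nabla g\|_{L^2}=\sqrt{3/2}\;\varepsilon.$$

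So the kinetic part is $\sum_j\int p_j\cdot\nabla_{q_j}\Phi\,F+O(\lambda\varepsilon)$.

For the interaction, apply Proposition 7 to $N\Phi$ and each pair $j<k$. Each pair contributes an error of at most $CN^{-2}L^3\ell^{3/2}\varepsilon$. Since $G_\varepsilon$ is odd, the main terms add up to the force term of $\mathcal L$. This proves (L).

*Hartree–Fock evolution.* Write $m=m_{\omega(t)}$. Property (P) follows from $m\le1$. At the time considered, put

$$\phi(z)=N\int\Phi(z,z_2,\dots,z_N)\,m^{\otimes(N-1)}\,dz_2\cdots dz_N-\text{const}.$$

By admissibility, the constant can be chosen so that $|\phi|\le1$. Also $|\nabla_q\phi|\le\lambda$ and $|\nabla_p\phi|\le\mathbf 1_{|p|\le L}$. We have

$$\frac d{dt}\int\Phi F_t=\frac i{N\hbar}\operatorname{tr}\Big(\omega\,\big[\tfrac12|P|^2+K*\rho_\omega-X_\omega,\ \operatorname{Op}\phi\big]\Big).$$

The kinetic term is treated as above.

The direct term is the commutator in Proposition 7 for the type II vector and the function $\phi(z_1)$. Up to $O(L^3\ell^{3/2}\varepsilon)$, it equals

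$$\sum_j\int\bar G(q_j)\cdot\nabla_{p_j}\Phi\;F,\qquad\text{where }\ \bar G(q)=\int G_\varepsilon(q-q')\,m(z')\,dz'.$$

By independence and the variance bound,

$$\int\Big|\bar G(q_j)-\frac1N\sum_kG_\varepsilon(q_j-q_k)\Big|F\le C\|G_\varepsilon\|_\infty N^{-1/2}\le C\varepsilon.$$

So we may replace $\bar G(q_j)$ by the force in $\mathcal L$.

For the exchange term, Hardy's inequality and Lemma 5 give

$$\|X_\omega\|_2^2\le CN^{-2}\operatorname{tr}\big((1-\Delta)\omega^2\big)\le CN^{-1}\hbar^{-2}.$$

This term is therefore at most $2(N\hbar)^{-1}\|\omega\|_2\|X_\omega\|_2\le C/(N\hbar^2)\le C\varepsilon$. ∎

## 5. Stability

This section uses no quantum mechanics.

**Proposition 9.** *Let $F\in C([0,T];L^1)$ be a family of symmetric probability densities satisfying (P) and (L). Put $D(t)=\int W(\mu_Z,f_t)F_t\,dZ$. Then for every $\eta\in[\varepsilon,\frac12]$,*

$$\sup_{t\le T}D(t)\le\exp\big(C|\log\eta|^{3/4}\big)\,\big(D(0)+\eta\big).$$

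*If $f_0$ has compact support in $v$, the exponent $3/4$ can be replaced by $1/2$.*

*Proof.* Put $\ell_\eta=1+|\log\eta|$. Since $\varepsilon\le\eta$, we have $\varepsilon\ell^k\le C\eta\,\ell_\eta^k$ for $k=1$ and $k=\frac32$.

**Step 1: the test function.** By (V), there is $L_0\le C\ell_\eta^{1/2}$ with $\int_{|v|>L_0}f_0\le\eta$. For compact velocity support we can take $L_0\le C$.

Let $\tilde f_0$ be the normalized restriction of $f_0$ to $|v|\le L_0$. Put $\tilde f_t=\tilde f_0\circ\chi_t^{-1}$, and let $\tilde\rho_t$ be its spatial density. Set

$$L=L_0+T\|E\|_\infty+1,\qquad\lambda=(\ell_\eta+L^3)^{1/2}.$$

Then $\tilde f_t\le2f_t$, $\|\tilde f_t-f_t\|_{L^1}\le2\eta$, and $\tilde f_t$ is supported in $|v|\le L-1$. Define

$$\Phi_t(Z)=W_\lambda(\mu_Z,\tilde f_t).$$

If $|p_j|>L$, then $d_\lambda(z_j,\cdot)=1$ on the support of $\tilde f_t$. Together with the triangle inequality, this shows that $\Phi_t$ is $(L,\lambda)$-admissible. It is also Lipschitz in $t$, uniformly in $Z$, because the points in the support of $\tilde f_t$ move at bounded speed.

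**Step 2: slow particles do not cluster.** Tile $\mathbb R^3$ by cubes $Q$ of side $\varepsilon$. Put

$$n_Q=\#\{j:\ q_j\in Q,\ |p_j|\le L\},\qquad\Lambda=\tfrac{4\pi}3N\varepsilon^3L^3\ge c\sqrt N.$$

Call $Z$ *good* if $n_Q<e^2\Lambda$ for all $Q$. With expectations taken under $F_t$, property (P) gives

$$\mathbb E\binom{n_Q}k\le\frac\Lambda k\,\mathbb E\binom{n_Q}{k-1}\le\dots\le\frac{\Lambda^{k-1}}{k!}\,\mathbb E\,n_Q.$$

Take $k=\lceil e^2\Lambda\rceil$ and sum over $Q$. This gives

$$\mathbb P(Z\text{ is not good})\le\frac N\Lambda\Big(\frac{e\Lambda}k\Big)^k\le\frac N\Lambda e^{-\Lambda}\le C\varepsilon^3.\tag{11}$$

**Step 3: differentiating the cost.** Let $(t,Z)$ be a point where $\Phi$ is differentiable. Take an optimal plan $\Pi=\frac1N\sum_j\delta_{z_j}\otimes\Pi_j$ between $\mu_Z$ and $\tilde f_t$. Write its points as $(q,p;x,v)$, and let $\mathcal M=\{d_\lambda<1\}$. At $\Pi$-almost every point of $\mathcal M$, we have $|p|\le L$ and $|q-x|<1/\lambda$. Moreover,

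$$\Phi_t(Z)=\int_{\mathcal M}\big(\lambda|q-x|+|p-v|\big)\,d\Pi+\Pi(\mathcal M^c).\tag{12}$$

Move $Z$ in the direction of the vector field $\mathcal L$, and move $(x,v)$ along the Vlasov flow. The transported plan bounds $\Phi$ from above at later times, with equality at time $t$. On $\mathcal M^c$ the cost is maximal and cannot increase. Hence

$$(\partial_t+\mathcal L)\Phi\le\int_{\mathcal M}\Big(\lambda|p-v|+\Big|\frac1N\sum_kG_\varepsilon(q-q_k)-E_t(x)\Big|\Big)d\Pi.\tag{13}$$

For every $Z$, the right side is at most $\lambda\Phi+C\varepsilon^{-2}$.

Since $\tilde\rho_t$ is bounded and has mass one, for all $y\in\mathbb R^3$ and $0\le R\le12$ we have

$$\int\frac{\tilde\rho_t(x)\,dx}{|x-y|^{1+a}}\le C,\qquad\int_{|x-y|\le R}\frac{\tilde\rho_t(x)\,dx}{|x-y|^{1+a}}\le CR,\qquad\int_{|x-y|\ge\eta}\frac{\tilde\rho_t(x)\,dx}{|x-y|^{2+a}}\le C\ell_\eta.\tag{14}$$

By (5), Fubini's theorem and the first of these bounds,

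$$\int|E_t-G_\varepsilon*\tilde\rho_t|\,\tilde\rho_t\le C\ell\varepsilon+C\|\rho_t-\tilde\rho_t\|_{L^1}\le C\lambda^2\eta.$$

Therefore $(\partial_t+\mathcal L)\Phi\le\lambda\Phi+C\lambda^2\eta+\mathcal J$, where primes denote a second copy of the variables and

$$\mathcal J=\int_{\mathcal M}\int\big|G_\varepsilon(q-q')-G_\varepsilon(x-x')\big|\,d\Pi'\,d\Pi.$$

**Step 4: the force estimate.** Suppose that $Z$ is good. The $q$-marginal of $\Pi|_{\mathcal M}$ then gives mass at most $CL^3\varepsilon^3$ to each cube. On each cube, the function $(\varepsilon+|q-y|)^{-2}$ is comparable to its average. By (4), it follows that

$$\int_{\mathcal M}\mathbf 1_{|q-y|\le R}\,|G_\varepsilon(q-y)|\,d\Pi\le CL^3(R+\varepsilon)\qquad(y\in\mathbb R^3,\ 0\le R\le12).\tag{15}$$

We split $\mathcal J$ into two parts.

*The primed point lies outside $\mathcal M$.* Fix it and integrate over the unprimed point, bounding the two kernels separately.

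* The kernel $|G_\varepsilon(x-x')|$ contributes at most $C$, by (14).
* Where $|q-q'|\ge1/\lambda$, we have $|x-q'|\le2|q-q'|$. So $|G_\varepsilon(q-q')|\le C|x-q'|^{-1-a}$, which also contributes at most $C$.
* Where $|q-q'|<1/\lambda$, the contribution of $|G_\varepsilon(q-q')|$ is at most $CL^3(\lambda^{-1}+\varepsilon)$, by (15).

Since $\Pi(\mathcal M^c)\le\Phi\le1$ and $L^3\le\lambda^2$, this part of $\mathcal J$ is at most $C\lambda\Phi+C\lambda^2\eta$.

*Both points lie in $\mathcal M$.* The integrand is symmetric in the two points. At the cost of a factor $2$, assume that $|q'-x'|\le|q-x|$. Fix the unprimed point, put $\delta=|q-x|+\eta\le2$, and integrate over the primed point.

* Where $|x-x'|\ge4\delta$, the segment from $x-x'$ to $q-q'$ has length at most $2\delta$ and stays at distance at least $|x-x'|/2$ from the origin. By (4), the integrand is at most $C\delta|x-x'|^{-2-a}$. By (14), this contributes at most $C\ell_\eta\delta$.
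* Where $|x-x'|<4\delta$, we have $|q-q'|\le6\delta$. Bounding the two kernels separately by (14) and (15) gives at most $CL^3\delta$.

By (12), this part of $\mathcal J$ is at most $C\lambda^2\int_{\mathcal M}\delta\,d\Pi\le C\lambda\Phi+C\lambda^2\eta$.

We have shown that, for almost every $(t,Z)$,

$$(\partial_t+\mathcal L)\Phi\le C\lambda\Phi+C\lambda^2\eta+C\varepsilon^{-2}\,\mathbf 1_{Z\text{ not good}}.\tag{16}$$

**Step 5: conclusion.** Let $\mathcal D(t)=\int\Phi_tF_t$, and write

$$\mathcal D(t+s)-\mathcal D(t)=\int(\Phi_{t+s}-\Phi_t)F_{t+s}+\int\Phi_t(F_{t+s}-F_t).$$

Step 1 and (L) show that $\mathcal D$ is Lipschitz. Divide by $s$ and let $s\to0$. For the first term, use dominated convergence and the $L^1$ continuity of $F$. For the second, use (L). Together with (11) and (16), this gives, for almost every $t$,

$$\mathcal D'(t)\le\int(\partial_t+\mathcal L)\Phi_t\,F_t+C\lambda^5\eta\le C\lambda\,\mathcal D(t)+C\lambda^5\eta.$$

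We also have $\mathcal D(0)\le\lambda(D(0)+2\eta)$ and $D(t)\le\mathcal D(t)+2\eta$. Grönwall's lemma gives $D(t)\le e^{C\lambda}(D(0)+\eta)$. Finally, $\lambda\le C\ell_\eta^{3/4}$ in general, and $\lambda\le C\ell_\eta^{1/2}$ for compact velocity support. ∎

**Proof of Theorem 1.** For pure states of finite kinetic energy, Propositions 8 and 9 give

$$D_N(t)\le\exp\big(C|\log\eta|^{3/4}\big)\,(D_N(0)+\eta),\qquad\varepsilon\le\eta\le\tfrac12,$$

with $C$ independent of the state. Both sides are affine in $\Gamma_N(0)$ and continuous in trace norm. So the inequality holds for all fermionic states. The choice $\eta=\varepsilon$ proves the theorem.

If $D_N(0)\to0$, the choice $\eta=\max(\varepsilon,D_N(0))$ shows that $\sup_{t\le T}D_N(t)\to0$. ∎

## 6. Initial data and the proof of Theorem 3

Let $\|\cdot\|_{BL}$ be the norm dual to the test functions with $|\phi|\le1$ and $\operatorname{Lip}\phi\le1$. On probability measures, the distance it induces is equivalent to $W$. The next lemma is the standard dyadic argument; compare [FG].

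**Lemma 10.** *Let $\mu$ be a random finite positive measure on $\mathbb R^6$ whose mean $m$ is a probability measure. Suppose that $\int|z|^2dm\le C$ and that $\operatorname{Var}\mu(B)\le m(B)/N$ for all Borel sets $B$. Then $\mathbb E\|\mu-m\|_{BL}\le CN^{-1/6}$.*

*Proof.* Let $\mathcal Q_n$ be the set of dyadic cubes of side $2^{-n}$. Expanding a test function in its successive dyadic averages gives

$$\|\mu-m\|_{BL}\le C\sum_{n\ge0}2^{-n}\sum_{Q\in\mathcal Q_n}|\mu(Q)-m(Q)|.$$

By Cauchy–Schwarz, the subcubes of a unit cube $Q_0$ contribute, in expectation, at most

$$C\sum_{n\ge0}2^{-n}\min\Big\{m(Q_0),\ 2^{3n}\sqrt{m(Q_0)/N}\Big\}\le CN^{-1/6}\,m(Q_0)^{5/6}.$$

The sum of $m(Q_0)^{5/6}$ over all unit cubes is bounded. This follows from Hölder's inequality, the second moment bound, and $\sum_{k\in\mathbb Z^6}(1+|k|)^{-10}<\infty$. ∎

For $\operatorname{tr}\gamma=N$ we have $\int|z|^2m_\gamma=N^{-1}\operatorname{tr}(|x|^2+|P|^2)\gamma+3\hbar$. So (M) bounds the second moment of $m_\gamma$.

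**Proof of Theorem 3.** Apply Propositions 8 and 9 to $F_t=m_{\omega_N(t)}^{\otimes N}$. By convexity, $W(m_{\omega_N(t)},f_t)\le D(t)$. By Lemma 10, $D(0)\le W(m_{\omega_N(0)},f_0)+CN^{-1/6}$. Now choose $\eta$ as in the proof of Theorem 1. ∎

**Proof of Proposition 2.**

(1) Since $f_t\le1$, the $N$ balls of radius $cN^{-1/6}$ centred at the $z_j$ carry at most half the mass of $f_t$ when $c$ is small. The remaining mass must move at least this distance.

(2) The function $\mathcal T\Psi$ is again a Slater determinant of orthonormal functions. Hence $N(N-1)F^{(2)}\le N^2F^{(1)}\otimes F^{(1)}$. This gives $\operatorname{Var}\mu_Z(B)\le N^{-1}\int_BF^{(1)}$, so Lemma 10 applies.

(3) Diagonalize $\operatorname{Op}(f_0)=\sum_i\alpha_i|e_i\rangle\langle e_i|$. Here $0\le\alpha_i\le1$ and $\sum_i\alpha_i=N$. Let $\xi_i$ be independent Bernoulli variables with means $\alpha_i$, and put $\tilde\omega=\sum_i\xi_i|e_i\rangle\langle e_i|$.

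The random density $m_{\tilde\omega}=N^{-1}\sum_i\xi_i|\mathcal Te_i|^2$ satisfies the hypotheses of Lemma 10. Its mean $m_{\operatorname{Op}f_0}$ is the convolution of $f_0$ with a Gaussian of width $\varepsilon$. By Markov's inequality, some realization satisfies

$$\|m_{\tilde\omega}-f_0\|_{BL}\le CN^{-1/6},\qquad\int|z|^2m_{\tilde\omega}\le C.$$

Testing against the constant $1$ shows that its rank differs from $N$ by at most $CN^{5/6}$.

If the rank exceeds $N$, delete orbitals. If it is less than $N$, add orthonormal orbitals that are orthogonal to the range of $\tilde\omega$ and lie in the span of the first $N$ eigenfunctions of $|x|^2+|P|^2$. They exist by counting dimensions, and each has oscillator energy at most $C\hbar N^{1/3}\le C$.

The resulting rank-$N$ projection satisfies (M). Its Husimi function differs from $m_{\tilde\omega}$ by at most $CN^{-1/6}$ in $L^1$. Now apply (2). ∎

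## 7. Convergence in trace norm

We use the Berezin–Lieb inequality. For $0\le\gamma\le1$ and a concave function $\beta\ge0$ with $\beta(0)=0$, Jensen's inequality gives

$$\frac1N\operatorname{tr}\beta(\gamma)=\int\langle\varphi_z,\beta(\gamma)\varphi_z\rangle\,dz\le\int\beta(m_\gamma).\tag{17}$$

**Lemma 11.** *Let $0\le\gamma_N\le1$ and $\operatorname{tr}\gamma_N=N$. Suppose that $m_{\gamma_N}$ converges weakly to a probability density $f$, and that $\limsup N^{-1}\operatorname{tr}\gamma_N^2\le\int f^2$. Then $\|\gamma_N-\operatorname{Op}f\|_1=o(N)$.*

*Proof.* Put $B=\operatorname{Op}f-\gamma_N$. Since $\mathcal T\mathcal T^*\le1$, we have $\operatorname{tr}(\operatorname{Op}f)^2\le N\int f^2$. Since $0\le m_{\gamma_N}\le1$, we have $\int fm_{\gamma_N}\to\int f^2$. Therefore

$$\frac1N\|B\|_2^2\le\int f^2-2\int fm_{\gamma_N}+\frac1N\operatorname{tr}\gamma_N^2\le o(1).$$

Now $\operatorname{tr}B=0$, so $\|B\|_1=2\operatorname{tr}B_+$. Since $B\le\operatorname{Op}f$, the min–max principle bounds the positive eigenvalues of $B$ by the corresponding eigenvalues of $\operatorname{Op}f$. Splitting them at a level $\theta>0$ gives

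$$\operatorname{tr}B_+\le\operatorname{tr}\min(\operatorname{Op}f,\theta)+\theta^{-1}\|B\|_2^2.$$

We have $m_{\operatorname{Op}f}\to f$ in $L^1$. By (17), it follows that $\limsup N^{-1}\|B\|_1\le2\int\min(f,\theta)$. Let $\theta\to0$. ∎

**Proof of Theorem 4.**

*Weak convergence.* Since $\|m_\gamma-m_\omega\|_{L^1}\le N^{-1}\|\gamma-\omega\|_1$, both initial one-particle Husimi functions converge weakly to $f_0$.

In case (a), this implies $\int_{\Omega\times\Omega}F_0^{(2)}\to1$. Also $F_0^{(2)}\le N/(N-1)$ by (7), and $|\Omega|=1$. Hence $F^{(2)}_0\to f_0^{\otimes2}$ in $L^1$. So $D_N(0)\to0$ in both cases.

By Theorems 1 and 3, including the last assertion of Theorem 3, both $m_{\gamma_N(t_N)}$ and $m_{\omega_N(t_N)}$ converge weakly to $f_t$ whenever $t_N\to t$ in $[0,T]$.

*The Hilbert–Schmidt bound.* We claim that, for every such sequence,

$$\limsup\frac1N\operatorname{tr}\gamma_N(t_N)^2\le\int f_0^2=\int f_t^2.\tag{18}$$

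In case (a) the right side is $1$, and there is nothing to prove.

In case (b), we use the subadditivity inequality $\mathcal S(\Gamma_N)\le\operatorname{tr}\mathfrak s(\gamma_N)$. To see it, work in the occupation-number basis built from the eigenfunctions of $\gamma_N$. The entropy of $\Gamma_N$ is at most the Shannon entropy of its diagonal, which is at most the sum of the entropies of the occupation numbers.

The function $\beta(u)=\mathfrak s(u)+2u^2$ is concave on $[0,1]$, because $\mathfrak s''\le-4$. Since $\mathcal S(\Gamma_N(t))$ is conserved, (17) gives

$$\frac2N\operatorname{tr}\gamma_N(t_N)^2\le\int\beta\big(m_{\gamma_N(t_N)}\big)-\frac1N\mathcal S(\Gamma_N(0)).$$

On each ball, the functional $m\mapsto\int\beta(m)$ is weakly upper semicontinuous, by concavity. The tails are uniformly small: $\beta(u)\le Cu^{5/6}$, and

$$\int_{|z|>R}m^{5/6}\le\Big(\int|z|^2m\Big)^{5/6}\Big(\int_{|z|>R}|z|^{-10}\Big)^{1/6},$$

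where the second moment is bounded by Lemma 5. Hence

$$\limsup\frac2N\operatorname{tr}\gamma_N(t_N)^2\le\int\beta(f_t)-\int\mathfrak s(f_0)=2\int f_0^2,$$

because $\chi_t$ preserves Lebesgue measure. This proves (18).

The same bound holds for $\omega_N(t_N)$. Indeed, $\operatorname{tr}\omega_N(t_N)^2=\operatorname{tr}\omega_N(0)^2\le\operatorname{tr}\gamma_N(0)^2+o(N)$, and (18) applies at time zero.

By Lemma 11, both $\gamma_N(t_N)$ and $\omega_N(t_N)$ are within $o(N)$ of $\operatorname{Op}f_t$. Also $\|\operatorname{Op}(f_{t_N}-f_t)\|_1\le N\|f_{t_N}-f_t\|_{L^1}=o(N)$. The sequence $t_N$ was arbitrary, so the convergence is uniform on $[0,T]$.

*The rate (3).* Here $f_t=\mathbf 1_{\Omega_t}$, with $\Omega_t=\chi_t(\Omega)$. Put

$$\theta=\min\big\{1,\ C_N\big(W(m_{\omega_N(0)},f_0)+N^{-1/6}\big)\big\}\ge\varepsilon.$$

Let $\gamma$ denote either $\gamma_N(t)$ or $\omega_N(t)$. Theorem 1, Proposition 2 and Theorem 3 give $W(m_\gamma,f_t)\le\theta$.

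By (5), $|E_t(x)-E_t(x')|\le C\ell(|x-x'|+\varepsilon)$. Apply Grönwall's lemma to $\sqrt\ell\,|x-x'|+|v-v'|$ along two characteristics. This gives

$$|\chi_t^{-1}z-\chi_t^{-1}z'|\le e^{C\sqrt\ell}\,(|z-z'|+\varepsilon).$$

Since $\chi_t$ preserves measure, it follows that $|\{0<\operatorname{dist}(\cdot,\Omega_t)<s\}|\le C_Ns$ for $\varepsilon\le s\le1$. The mass of $m_\gamma$ at distance at least $s$ from $\Omega_t$ is at most $\theta/s$. Taking $s=\sqrt\theta$ and using $m_\gamma\le1$, we obtain

$$\frac1N\|\gamma-\operatorname{Op}f_t\|_2^2\le2-2\int_{\Omega_t}m_\gamma=2\int_{\Omega_t^c}m_\gamma\le C_N\sqrt\theta.$$

Finally, $\omega_N(t)$ is a projection of rank $N$. So $\omega_N(t)-\gamma_N(t)$ has at most $N$ positive eigenvalues, and it has trace zero. Therefore

$$\|\omega_N(t)-\gamma_N(t)\|_1\le2\sqrt N\,\|\omega_N(t)-\gamma_N(t)\|_2\le C_N\,N\,\theta^{1/4}.$$

This proves (3). ∎
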